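\documentclass[11pt,a4paper]{article}

\usepackage{a4wide}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\exc}{\mathrm{exc}}
\newcommand{\slk}{\mathrm{sl}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\MST}{\mathrm{MST}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}

\title{$\left(\frac{3}{2}-10^{-7}\right)$-approximation for Metric TSP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For graphic metrics, the Travelling Salesman Problem has had approximation factors well below $\frac32$ since the work of M\"omke and Svensson. For general metrics the best known factor is about $\frac32-10^{-34}$, and it comes from a long analysis of the max entropy algorithm. We give a different algorithm, which returns in every metric a tour of expected cost at most $\frac32-10^{-7}$ times the Held-Karp bound. The proof is short and does not use the structure of crossing near-minimum cuts. It balances a rounding based on nowhere-zero flows against versions of Christofides's algorithm that delete tree edges before correcting parity. The same factor follows for the Travelling Salesman Path Problem.
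\vspace{0.3cm}

\noindent {\bf Subject Classification:} approximation algorithms, travelling salesman problem
\end{abstract}

\section{Introduction and related work}

An instance of the metric Travelling Salesman Problem (TSP) is a finite metric space, and the task is to find a cheapest cycle through all its points. Christofides~\cite{christofides} and Serdyukov~\cite{serdyukov} gave a $\frac32$-approximation, and Wolsey~\cite{wolsey} showed that this factor also holds against the Held-Karp relaxation. The integrality gap of that relaxation is conjectured to be $\frac43$. In the Travelling Salesman Path Problem (TSPP) we ask for a path with prescribed ends instead of a cycle. Zenklusen~\cite{zenklusen} gave a $\frac32$-approximation for it, and Traub, Vygen and Zenklusen~\cite{tvz} reduced it to TSP with an arbitrarily small loss.

The factor $\frac32$ was first beaten for graphic metrics, the shortest path metrics of unweighted graphs, by Oveis Gharan, Saberi and Singh~\cite{oss}. M\"omke and Svensson~\cite{momke} then reached $1.461$ using pairs of edges of which either one may be removed. This was improved to $\frac{13}{9}$ by Mucha~\cite{mucha}, to $\frac75$ by Seb\H{o} and Vygen~\cite{sv}, and recently to $\frac{89}{64}$ by Gupta, Sohrabi and Tun\c{c}el~\cite{gst}. These methods exploit the fact that all edges of the graph have the same cost.

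For general metrics, Karlin, Klein and Oveis Gharan~\cite{kko,kko2} proved that the approximation factor and the integrality gap are at most $\frac32-10^{-36}$. Gurvits, Klein and Leake~\cite{gkl} improved this to about $\frac32-10^{-34}$. These proofs analyse the parities of all near-minimum cuts in a max entropy spanning tree, using polygon representations and strong properties of stable polynomials.

\subsection{Our results}

We show that adding and removing edges also works in general metrics.

\begin{theorem}\label{thm:main}
There is a randomized polynomial time algorithm for metric TSP whose tour has expected cost at most $\frac32-10^{-7}$ times the value of the Held-Karp relaxation. In particular, the integrality gap of the relaxation is at most $\frac32-10^{-7}$.
\end{theorem}

This is still far from $\frac43$, and we have not optimized the constant.

We group the points into nested clusters according to the scale of the edge costs. If Christofides's algorithm performs badly, then almost all clusters are almost minimum cuts. The \emph{defect} measures how far the LP solution is from joining the children of each cluster by a tree of connections of value $1$. If the defect is small, we join most neighbouring children by a pair of edges, and find an even subgraph that contains exactly one edge of each pair with probability $\frac{8}{15}$. This gives a factor close to $\frac{22}{15}$. If the defect is large, we find many children whose tree edge can be deleted, because parity correction is likely to reconnect them for free.

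Several ingredients come from earlier work. The pairs are modelled on the removable pairings of~\cite{momke}, except that their two edges need not share an endpoint. We choose them by extending the rooted connectivity polyhedra of Frank and Tardos~\cite{ft,frank}. The even subgraph is found as in Jaeger's proof of the 8-flow theorem~\cite{jaeger}. Deleting tree edges before parity correction is due to Seb\H{o} and van Zuylen~\cite{svz}, who used it for TSPP, and stars with a charge for reconnection appear in~\cite{gst}. The separate treatment of cycle-like cuts resembles~\cite{kko} and the work of Jin, Klein and Williamson~\cite{jkw}. Max entropy trees are used once, in Section~\ref{sec:rest}, and only through their basic properties.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} recalls the tools we need and defines the clusters and the defect. Section~\ref{sec:small} gives a tour that is cheap when the defect is small. Section~\ref{sec:large} gives a tour that is cheap when the defect is large, up to one remaining term, which is handled in Section~\ref{sec:rest}. In Section~\ref{sec:applications} we combine the bounds and apply them to TSP and TSPP.

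\section{Preliminaries}\label{sec:prelim}

We write $\delta(X)$ for the set of edges leaving $X$, $E[X]$ for the set of edges inside $X$, and $x(X,Y)$ for the $x$-value of the edges between disjoint sets $X$ and $Y$. Also, $a^+=\max(a,0)$.

\paragraph{Held-Karp Relaxation and Parity Correction.}
We assume that there are $n\ge3$ points, at positive distances $c$. The relaxation is
\[ \min \sum_e c_ex_e \ \textrm{ subject to } \ x(\delta(v))=2 \textrm{ for all } v,\quad x(\delta(X))\ge2 \textrm{ for all proper } X\ne\emptyset,\quad x\ge0. \]
Let $x$ be an optimal solution and $L$ its value. Much as in~\cite{kko}, we split one point into two copies, each of which receives half of every incident edge. Call the resulting vertex set $V$. We join both copies to a new vertex $o$ by edges of cost $0$ and value $1$, and let $G$ be the support graph on $V\cup\{o\}$. All degrees are still $2$ and all cuts are still at least $2$. Hence the \emph{excess}
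\[ \exc(X)=\tfrac12x(\delta(X))-1=|X|-1-x(E[X]) \]
is nonnegative for all nonempty $X\subseteq V$, and $\exc(V)=0$. In other words, $x$ restricted to $G[V]$ lies in the spanning tree polytope. Let $\MST$ be the cost of a minimum spanning tree of $G[V]$, and let $\Delta=L-\MST\ge0$.

A \emph{tour} is a multiset of edges of $G$ that has even degrees and connects $V$. By identifying $o$ with the two copies and shortcutting, we can turn a tour into a TSP solution of no greater cost.

\begin{definition}
A \emph{skeleton} is a set $F$ of edges together with a list of \emph{gaps} $(r,B,g)$, where $r,B\subseteq V$ are disjoint and $g$ is an edge between them, such that:
\begin{enumerate}
\item $|F\cap\delta(r)|$ is odd for every gap, and
\item if for every gap we add to $F$ an arbitrary edge between $r$ and $B$, then $V$ becomes connected.
\end{enumerate}
The \emph{cost} of the skeleton is $c(F)+\sum_{(r,B,g)}c_g\bigl(x(\delta(r))-x(r,B)\bigr)$.
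\end{definition}

\begin{lemma}\label{lem:skeleton}
From a skeleton of cost $C$ we can compute a tour of expected cost at most $C+L/2$.
\end{lemma}

\begin{proof}
The vector $x/2$ has value at least $1$ on every cut. By the theorem of Edmonds and Johnson~\cite{ej}, we can therefore sample an edge set $J$ that has the same odd-degree vertices as $F$ and contains each edge $e$ with probability at most $x_e/2$. Take $F+J$, and add two copies of $g$ for every gap such that $J$ has no edge between $r$ and $B$. The result is a tour.

Since $|J\cap\delta(r)|$ is odd, we add $g$ only if $J$ contains an edge of $\delta(r)$ that does not go to $B$. This has probability at most $\frac12(x(\delta(r))-x(r,B))$.
\end{proof}

A minimum spanning tree is a skeleton without gaps. It gives the bound of Christofides's algorithm, which is $\frac32L-\Delta$.

\paragraph{Random Spanning Trees.}
The following facts are collected in Sections~1 and~2 of~\cite{kko}. The first one is due to Asadpour et al.~\cite{agmos}.

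\begin{theorem}\label{thm:trees}
For any $\varepsilon>0$, in time polynomial in the input size and $\log(1/\varepsilon)$, we can sample a spanning tree $T$ of $G[V]$, with probability proportional to a product of edge weights, so that $\Pr[e\in T]\le(1+\varepsilon)x_e$ for all $e$.

Let $S\subseteq V$ and $q=|S|-1-\mathbb{E}|T\cap E[S]|$. Conditioned on $T[S]$ being connected, the following hold.
\begin{enumerate}
\item The part of $T$ in $E[S]$ is independent of the rest of $T$.
\item If $A\cap E[S]=\emptyset$, then $|T\cap A|$ is distributed as a sum of independent Bernoulli variables. The conditioning lowers its mean by an amount in $[0,q]$.
\item If $A\subseteq E[S]$, then the conditioning raises the mean of $|T\cap A|$ by an amount in $[0,q]$.
\end{enumerate}
\end{theorem}

We take $\varepsilon=10^{-12}/n$ and calculate as if the marginals were exactly $x$, so that $q=\exc(S)$. This changes each mean by less than $10^{-11}$ and the cost of $T$ by at most $10^{-12}L$. The rounding of our constants absorbs both errors.

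\paragraph{Clusters and the Defect.}
For $t>0$, let $P(t)$ be the partition of $V$ into the components formed by the edges of $G[V]$ of cost less than $t$. Put $\gamma=\frac1{30}$ and $\beta=1+\gamma$. The \emph{thresholds} are the numbers $\tau\beta^i$ for $i\in\mathbb{Z}$, where $\tau\in[1,\beta)$ is chosen below. A \emph{cluster} is a class of $P(t)$ for some threshold $t$. The clusters form a laminar family that contains $V$ and all singletons.

Let $S$ be a cluster with at least two vertices. All sums over $S$ will range over such clusters. Let $t_S$ be the largest threshold for which $P(t_S)$ splits $S$, and call the $k_S$ resulting classes the \emph{children} of $S$. An edge \emph{belongs} to $S$ if it joins two different children. Every edge of $G[V]$ belongs to exactly one cluster. The set $E_S$ of edges belonging to $S$ satisfies
\begin{equation}\label{eq:mass}
x(E_S)=k_S-1+\sum_{v\textrm{ child of }S}\exc(v)-\exc(S).
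\end{equation}
Every edge of $E_S$ costs at least $t_S$. We call it \emph{cheap} if it costs less than $\beta t_S$. Let $\ell_S$ be the $x$-value of the edges of $E_S$ that are not cheap, and define the \emph{errors}
\[ D_S=\exc(S)+\ell_S+4\sum_{v\textrm{ child of }S}\exc(v),\qquad \cD=\sum_St_SD_S. \]

\begin{lemma}\label{lem:error}
We can choose $\tau$ so that $\cD\le153\Delta$.
\end{lemma}

\begin{proof}
Let $f(t)$ be the total excess of the classes of $P(t)$, plus the $x$-value of the edges of cost at least $t$ that lie inside these classes. The edges of cost at least $t$ have total value $|P(t)|-1+f(t)$. Since $\MST=\int_0^\infty(|P(t)|-1)\,dt$, we get $\int_0^\infty f(t)\,dt=\Delta$.

The children of $S$ are counted in $f(t_S)$, while $\exc(S)+\ell_S$ is counted in $f(\beta t_S)$. Hence $\cD\le5\sum_ttf(t)$, where $t$ ranges over the thresholds. If $\log_\beta\tau$ is uniform in $[0,1)$, this sum has mean $\Delta/\ln\beta\le30.5\Delta$. It is piecewise linear in $\tau$ with polynomially many pieces, so a suitable $\tau$ can be found.
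\end{proof}

Let $K_S$ be the simple graph on the children of $S$ in which two children are adjacent if a cheap edge joins them. This graph is connected. For an edge $e=uv$ of $K_S$, let $\bar x_e$ be the $x$-value of the cheap edges between $u$ and $v$, and let $g_e$ be the cheapest of them. Define the \emph{price} $p_e\in[0,\gamma]$ by $c(g_e)=t_S(1+p_e)$.

\begin{lemma}\label{lem:weights}
We can compute weights $w\ge0$ on the edges of $K_S$ such that:
\begin{enumerate}
\item $w(E[R])\le|R|-1$ for every nonempty set $R$ of children,
\item $(1+2\exc(v))\,w_e\le\bar x_e$ whenever $v$ is an end of $e$, and
\item the total weight is at least $k_S-1-D_S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w'\le\bar x$ be a maximal vector with the first property. By the rank formula for polymatroids (see~\cite{schrijver}), its total is the minimum, over all partitions of the children, of $\sum_R(|R|-1)$ plus the $\bar x$-value between the classes $R$. We have $\bar x(E[R])\le|R|-1+\sum_{v\in R}\exc(v)$. So the total of $w'$ is at least the total of $\bar x$ minus $\sum_v\exc(v)$. By~\eqref{eq:mass}, this equals $k_S-1-\exc(S)-\ell_S$.

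Now divide each $w'_{uv}$ by $1+2\max(\exc(u),\exc(v))$. The weight lost is at most
\[ \sum_v(2+2\exc(v))\frac{2\exc(v)}{1+2\exc(v)}\le4\sum_v\exc(v). \qedhere\]
\end{proof}

For an induced subgraph $R$ of $K_S$, let $\deg_R(v)$ be the $w$-weighted degree of $v$. Let $\slk(R)=|R|-1-w(E[R])$ be the \emph{slack} of $R$. Lemma~\ref{lem:weights} gives
\[ \deg_R(v)\le2,\qquad \slk(R)\ge0,\qquad \slk(K_S)\le D_S,\qquad \sum_{v\in R}(2-\deg_R(v))=2+2\slk(R). \]

\begin{definition}
The \emph{defect} of a tree in $K_S$ is the sum of $1-w_e$ over its edges. Let $N_S$ be the minimum defect of a spanning tree of $K_S$, and let $\cN=\sum_St_SN_S$.
\end{definition}

Finally, we give each cluster the \emph{budget} $b_S=t_S\bigl(k_S-1+\sum_ew_ep_e\bigr)$.

\begin{fact}\label{fact:budget}
$\sum_Sb_S\le L$.
\end{fact}

\begin{proof}
The edges of $E_S$ contribute at least $t_S(x(E_S)+\sum_ew_ep_e)$ to $L$. By~\eqref{eq:mass}, this is $b_S+t_S(\sum_v\exc(v)-\exc(S))$. In the sum over $S$, the excess of each cluster is added at the threshold of its parent and subtracted at its own, smaller, threshold.
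\end{proof}

\section{New upper bound for small defect}\label{sec:small}

In this section we prove the following bound.

\begin{lemma}\label{lem:small}
We can compute a tour of expected cost at most $1.47L+1.12\,\cN+221\,\cD$.
\end{lemma}

We first sample a well-connected multigraph that costs about $2L$, and then choose an even subgraph of it.

Let $\eta=\frac1{400}$, and call a cluster \emph{good} if its excess is at most $\eta$. The singletons and $V$ are good. The \emph{parts} of a good cluster $S$ are the maximal good clusters properly contained in $S$. Replace every edge $e$ of $G$ by two opposite arcs, each of value $y=x_e/(1-\eta)$.

\begin{definition}
A \emph{bi-set} of a good cluster $S$ is a pair $(X,X^+)$ of unions of parts of $S$ with $\emptyset\ne X\subseteq X^+$. Its \emph{demand} is $2$ minus the number of parts in $X^+\setminus X$. An arc \emph{enters} the bi-set if its head is in $X$ and its tail is outside $X^+$. For distinct parts $u,v$ of $S$, the \emph{bundle} $(u,v)$ is the set of all arcs from $u$ to $v$.
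\end{definition}

\begin{lemma}\label{lem:rounding}
We can sample a multiset $H$ of arcs, with expected multiplicities $y$, such that:
\begin{enumerate}
\item the number of arcs of $H$ entering each bi-set is at least its demand, and
\item the number of arcs of $H$ in each bundle is the $y$-value of the bundle, rounded up or down.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the polytope of vectors $0\le z\le2$ that satisfy these constraints. It contains $y$. This is clear for demands other than $1$. If $X^+=X\cup u$ for a part $u$, then the edges from $X$ to the outside of $X^+$ have $x$-value
\[ \tfrac12\bigl(x(\delta(X))+x(\delta(X\cup u))-x(\delta(u))\bigr)\ge1-\eta. \]
The constraints can be separated by minimum cut computations. It therefore suffices to show that the polytope is integral. We show that the system is totally dual integral by the method of Edmonds and Giles~\cite{eg}.

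Order the bi-sets by componentwise inclusion. Suppose that the support of an optimal dual solution contains two incomparable bi-sets whose first components intersect. They are bi-sets of the same cluster, since a bi-set of a smaller good cluster lies inside a single part of a larger one. Move some dual weight from these two bi-sets to their componentwise intersection and union.

The demand is modular, and no arc enters more of the two new bi-sets than of the two old ones. So the solution stays feasible and optimal. Its total weight is unchanged, and the weighted sum of $(|X|+|X^+|)^2$ increases. Hence there is an optimal dual solution in whose support any two bi-sets with intersecting first components are comparable.

This support forms a forest under inclusion. Build a directed tree with one node for each member of the support and one additional root. Each member is represented by the edge from its node to the node of its parent, or to the root if it has no parent. The members whose first component contains the head of a given arc form a chain, and the arc enters an initial segment of this chain. So each arc corresponds to a directed path, possibly empty, which ends at the first member of the chain that it does not enter, or at the root.

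All arcs of a bundle $(u,v)$ end at the same node. Indeed, they enter every member of their chain that lies inside $v$, and every other member of the chain contains $v$ in its first component and does not split $u$. Attach a pendant edge for the bundle at this node, and extend the paths of its arcs along it. The rows of the support and of the bundles now form a network matrix, which is totally unimodular. Thus the dual has an integral optimum for every integral objective.
\end{proof}

An edge set is \emph{even} if all its degrees are even.

\begin{lemma}\label{lem:flow}
Let $H'$ be a multigraph with a spanning tree $T_0$. Let $I_1,\ldots,I_k$ be disjoint edge sets, each consisting of one edge of $T_0$ and at most one edge outside $T_0$. Suppose that no $I_i$ is a cut of $H'$. Then we can sample an even set $F$ such that each $|F\cap I_i|$ is odd with probability $\frac8{15}$, and each edge is in $F$ with probability $0$ or $\frac8{15}$.
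\end{lemma}

\begin{proof}
The even sets form a vector space over $\mathrm{GF}(2)$. The linear form $\lambda_i(F)=|F\cap I_i|\bmod2$ is nonzero, because $I_i$ is not a cut. We claim that any set $\Lambda$ of distinct forms $\lambda_i$ of rank $r$ has at most $4r$ elements.

The fundamental cycles of $T_0$ form a basis of the space. So we can choose $r$ non-tree edges such that the forms in $\Lambda$ remain distinct and nonzero on the even sets of the graph $H''$ formed by $T_0$ and these $r$ edges. For all but at most $r$ indices $i$, the restriction of $\lambda_i$ to $H''$ is the form of a single edge.

The edges of $H''$ give at most $3r$ distinct nonzero forms. To see this, contract the bridges, and contract all but one edge in every class of edges with the same form. The cycle space still has dimension $r$, and the resulting graph has either one vertex or minimum degree at least $3$. It therefore has at most $3r$ edges. This proves the claim.

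By the matroid partition theorem of Edmonds~\cite{edmonds}, we can split the distinct forms $\lambda_i$ into four linearly independent sets. For $j=1,\ldots,4$, solve a linear system to find an even set $F_j$ on which all forms of the $j$-th set equal $1$. Let $F=\sum_j\alpha_jF_j$, where $\alpha$ is a uniformly random nonzero vector in $\mathrm{GF}(2)^4$. A linear form that does not vanish on all $F_j$ equals $1$ for exactly $8$ of the $15$ choices of $\alpha$.
\end{proof}

\begin{proof}[Proof (of Lemma~\ref{lem:small})]
In every $K_S$ fix a spanning tree of defect $N_S$. We call the edges of these trees \emph{links}. Sample $H$ from Lemma~\ref{lem:rounding}. For each link $e=uv$ we define a set $I_e$ of edges and a number $j_e$.
\begin{itemize}
\item If $u$ and $v$ are both good, then they are parts of the same good cluster. Let $j_e$ be the number of the two bundles $(u,v)$ and $(v,u)$ that contain no arc of $H$. Put into $I_e$ one arc of $H$ from each bundle that has one. By Lemma~\ref{lem:rounding}, $\mathbb{E}[j_e]\le2(1-w_e)$.
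\item If $u$ or $v$ is not good, let $j_e=2$.
\end{itemize}
Whenever $j_e=2$, we let $I_e$ consist of a new copy of $g_e$. Let $H'$ be the undirected multigraph formed by $H$ and these copies. Every cluster is connected in $H'$. One edge from each $I_e$, together with an edge of $H$ at $o$, forms a spanning tree $T_0$.

We claim that $H'-u$ is connected for every good cluster $u$. This is clear for $u=V$. Otherwise $u$ is a part of a good cluster $S$, and $H'-S$ is connected by induction. Every nonempty union $X$ of the other parts of $S$ receives an arc from outside $X\cup u$. Since these parts are connected, they are all connected to $H'-S$ in $H'-u$.

In particular $H'$ has no cut vertex, so it has no bridge. Suppose that a two-element set $I_{uv}$ is a cut. Then $H'-u$ and $H'-v$ both lie on the side of this cut that contains $o$. Together they cover all vertices, which is a contradiction. So Lemma~\ref{lem:flow} applies to the sets $I_e$ and gives an even set $F$. For every link $e$ with $F\cap I_e=\emptyset$, add two copies of $g_e$. The result is a tour.

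We now bound its expected cost for fixed $H$. If $j_e\ge1$, we add the two copies with probability $\frac7{15}$. If $I_e=\{f,f'\}$, and these edges are in $F$ with probabilities $\pi,\pi'\le\frac8{15}$, then we add them with probability $1-\frac12(\pi+\pi'+\frac8{15})$. Since $g_e$ is no more expensive than $f$ or $f'$, the expected cost of $f$, $f'$ and the copies is
\[ \pi\bigl(c_f-c(g_e)\bigr)+\pi'\bigl(c_{f'}-c(g_e)\bigr)+\tfrac{22}{15}c(g_e)\le\tfrac8{15}(c_f+c_{f'})+\tfrac25c(g_e). \]
Altogether the expected cost is at most
\[ \tfrac8{15}c(H)+\sum_{\textrm{links }e}\left(\tfrac25+\tfrac8{15}j_e\right)c(g_e). \]

We have $\mathbb{E}[c(H)]=2L/(1-\eta)$. The edges $g_e$ of the links of $S$ cost at most $b_S+\gamma t_SN_S$ in total, and each costs at most $\beta t_S$. At most $D_S/(4\eta)=100D_S$ children of $S$ are not good, and the links at each of them have total weight at most $2$. Hence the numbers $\mathbb{E}[j_e]$ for the links of $S$ sum to at most $2N_S+400D_S$. By Fact~\ref{fact:budget}, the expected cost of the tour is at most
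\[ \left(\frac{16}{15(1-\eta)}+\frac25\right)L+\left(\frac25\gamma+\frac{16}{15}\beta\right)\cN+\frac8{15}\cdot400\beta\,\cD. \]
The three coefficients are less than $1.4694$, $1.12$ and $221$.
\end{proof}

\section{New upper bound for large defect}\label{sec:large}

We now turn a large defect into savings for Christofides's algorithm. Call an edge of $K_S$ \emph{heavy} if $w_e\ge\frac7{12}$. An induced subgraph $R$ is a \emph{ring} if its heavy edges form a Hamiltonian cycle of $R$. Let $\chi(R)$ be $1$ if $R$ is a ring and $0$ otherwise. Define
\[ \omega(R)=\sum_{v:\ \deg_R(v)<7/4}(\deg_R(v)-1)^+,\qquad \Omega=\sum_St_S\bigl(\omega(K_S)+\chi(K_S)\bigr). \]
Each term of $\omega(R)$ is at most $3(2-\deg_R(v))$, so
\begin{equation}\label{eq:omega}
\omega(R)\le6+6\slk(R).
\end{equation}

\begin{lemma}\label{lem:large}
We can compute a skeleton of cost at most $L-A$, where $A$ satisfies
\[ \cN\le3000A+3.5\,\Omega+173\,\cD. \]
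\end{lemma}

The skeleton is built one cluster at a time, from the top down. Edges chosen for larger clusters affect the parities of the children, and we record this by marks.

\begin{definition}
Let $R$ be a connected induced subgraph of $K_S$ in which some vertices are \emph{marked}. A \emph{plan} for $R$ consists of a set $Q$ of edges and a family of \emph{stars} $(v,B)$, where $v\in R$, $B\subseteq R-v$ and $w(v,B)\ge1$. The edges of a star are those between $v$ and $B$. We require the following.
\begin{enumerate}
\item The stars are edge-disjoint. If for every star we join $v$ to an arbitrary vertex of $B$, then together with $Q$ we get a spanning tree on the vertices of $R$.
\item The centre $v$ of every star is \emph{odd}, meaning that it has odd degree in $Q$ if it is unmarked, and even degree in $Q$ if it is marked.
\end{enumerate}
The \emph{credit} of the plan is $\sum_{(v,B)}(w(v,B)-1)$, and its \emph{value} is
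\[ \textrm{credit}+\sum_{e\textrm{ in no star}}w_ep_e-\sum_{e\in Q}p_e. \]
\end{definition}

Since prices lie in $[0,\gamma]$, every plan satisfies
\begin{equation}\label{eq:value}
\textrm{value}\ge\textrm{credit}-\gamma\sum_{e\in Q}(1-w_e).
\end{equation}
Moreover, a spanning tree of $R$ of minimum price is a plan of value at least $-\gamma\,\slk(R)$. This is because we can raise $w$ to a point of the spanning tree polytope of $R$ by adding total weight $\slk(R)$.

Here is the local version of Lemma~\ref{lem:large}.

\begin{lemma}\label{lem:local}
For any marks, we can compute a plan for $K_S$ whose value $\val_S$ satisfies
\[ N_S\le3000\,\val_S+3.5\bigl(\omega(K_S)+\chi(K_S)\bigr)+173\,\slk(K_S). \]
\end{lemma}

Before proving it, we show how it is used.

\begin{proof}[Proof (of Lemma~\ref{lem:large})]
Start with $F=\emptyset$ and process the clusters from the top down. At $S$, mark the children $v$ for which $|F\cap\delta(v)|$ is odd, and take the plan of Lemma~\ref{lem:local}. Add $g_e$ to $F$ for every $e\in Q$. For every star $(v,B)$, create a gap between $v$ and the union of $B$, using the cheapest edge between them. Later steps do not change $F\cap\delta(v)$, so we obtain a skeleton.

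Consider a star with $z=w(v,B)\ge1$, and let $p$ be the least price of its edges. By Lemma~\ref{lem:weights},
\[ x(\delta(v))-x(v,B)\le2+2\exc(v)-(1+2\exc(v))z\le2-z. \]
So its gap costs at most $t_S(1+p)(2-z)\le t_S\bigl(1-(z-1)+zp\bigr)$, and $zp$ is at most the sum of $w_ep_e$ over the star. The edges of $Q$ and the stars number $k_S-1$ in total. Hence $S$ contributes at most $b_S-t_S\val_S$ to the cost of the skeleton. The claim follows from Fact~\ref{fact:budget}, with $A=\sum_St_S\val_S$.
\end{proof}

To prove Lemma~\ref{lem:local}, we first create stars of large credit greedily. Then we show that what remains has a simple structure.

\begin{definition}
A marked connected graph $R$ has a \emph{move} at $v$ if one of the following holds.
\begin{itemize}
\item[(a)] The vertex $v$ is marked, $R-v$ is connected, and $\deg_R(v)\ge\frac76$.
\item[(b)] There are a neighbour $u$ of $v$ and a component $B$ of $R-v-u$ such that $u$ has a neighbour in $B$ and $w(v,B)\ge\frac76$.
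\end{itemize}
If there is no move, then $R$ is \emph{stuck}.
\end{definition}

\begin{lemma}\label{lem:stuck}
If $R$ is stuck, we can find a spanning tree of $R$ with defect $N(R)$, a number $U(R)\ge0$, and a plan of credit at least $U(R)/2$ whose set $Q$ is contained in this tree, such that
\[ N(R)\le2U(R)+3\omega(R)+3\chi(R)+45\,\slk(R). \]
\end{lemma}

\begin{proof}
We treat each block of $R$ separately and take the union of the trees and of the plans. The slacks of the blocks sum to $\slk(R)$. A block that is a single edge goes into $Q$, and its defect equals its slack.

Let $C$ be a block with at least three vertices. Call $v\in C$ \emph{low} if $\deg_C(v)<\frac74$ and \emph{high} otherwise, and put $\sigma_C(v)=(\deg_C(v)-1)^+$. Since $C-v$ is connected and there is no move of type (b),
\begin{equation}\label{eq:nomove}
w(v,B)<\tfrac76\quad\textrm{for every edge $vu$ of $C$ and every connected } B\subseteq C-v-u.
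\end{equation}

\emph{Heavy edges.} Take a minimal subtree of $C-v$ that contains all neighbours of $v$ in $C$. It has at least two leaves. By~\eqref{eq:nomove}, each leaf $u$ satisfies $\deg_C(v)-w_{vu}<\frac76$. So no vertex has three heavy edges in $C$, and every high vertex has exactly two.

Suppose that all vertices have two heavy edges. Then these edges form disjoint cycles. An edge between two of these cycles would violate~\eqref{eq:nomove}, so $C$ is a ring.

\emph{The tree.} If $C$ is a ring, choose any vertex as the root. Otherwise choose a vertex with at most one heavy edge, which is necessarily low. Run a depth-first search of $C$ that follows a heavy edge to an unvisited vertex whenever it can, and order the vertices by the time of their first visit. The search tree is our tree in $C$. In the rest of this proof, \emph{parent} and \emph{successor} refer to the neighbours of a vertex above and below it in this tree. Applying~\eqref{eq:nomove} with $u$ the parent of $v$, we get:
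\begin{quote}
$(\ast)$ A non-root vertex $v$ does not have two heavy edges into the subtree of one successor.
\end{quote}
For a non-root vertex $v$, let $z(v)$ be the weight of its edges to earlier vertices. Put $d(v)=(1-z(v))^+$ and $s(v)=(z(v)-1)^+$. For every vertex $v$, let $\nu(v)$ be the weight of the non-tree edges from $v$ to later vertices. Counting the total weight of $C$ gives
\begin{equation}\label{eq:count}
N(C)=\slk(C)+\sum_v\nu(v),\qquad \sum_vd(v)=\slk(C)+\sum_vs(v).
\end{equation}

\emph{Bounding $\nu$.} If $v$ is the root and $u$ is the second vertex, then $\nu(v)\le\deg_C(v)-z(u)\le\sigma_C(v)+d(u)$. If $v$ is low and not the root, then $\nu(v)\le\deg_C(v)-z(v)\le\sigma_C(v)+d(v)$. Now let $v$ be a high non-root vertex with $\nu(v)>0$. There are two cases.
\begin{description}
\item[Case 1:] Some vertex $u$ has $v$ as its only earlier neighbour. Then $u$ is a successor of $v$, and $\nu(v)\le2-z(v)-z(u)\le d(v)+d(u)$.
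\item[Case 2:] There is no such vertex. Let $u$ be the last neighbour of $v$. The vertices before $u$, other than $v$, form a connected set that contains all the other neighbours of $v$. So $vu$ is heavy by~\eqref{eq:nomove}. As $\nu(v)>0$, the vertex $u$ is not the first successor of $v$. By the search rule, the edge to the first successor is heavy as well. By $(\ast)$, $u$ is not in its subtree, so $u$ is also a successor. Hence $\nu(v)\le2-z(v)-\frac76\le d(v)$.
\end{description}
Each $d(v)$ has been used at most twice. The root is low unless $C$ is a ring, and $\sigma_C\le1$. Therefore
\begin{equation}\label{eq:nu}
\sum_v\nu(v)\le2\sum_vd(v)+\sum_{v\textrm{ low}}\sigma_C(v)+\chi(C).
\end{equation}

\emph{Bounding $s$.} Suppose that a high vertex $v$ is a leaf of the tree. One of its heavy edges goes to an ancestor $u$ other than its parent. By the search rule, the tree edge from $u$ towards $v$ is heavy too. By $(\ast)$, $u$ is the root. Since the root then has two heavy edges, $C$ is a ring, and $v$ is the only leaf.

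Call a non-root vertex \emph{usable} if it is high, has $s(v)>0$, is not a leaf, and is not a cut vertex of $R$. Let $U(C)$ be the sum of $s(v)$ over the usable vertices. Since $s(v)\le\sigma_C(v)\le1$, we get
\begin{equation}\label{eq:s}
\sum_vs(v)\le U(C)+\sum_{v\textrm{ low or a cut vertex}}\sigma_C(v)+\chi(C).
\end{equation}

\emph{The plan.} A usable vertex $v$ is unmarked, since there is no move of type (a). We claim that it has exactly one successor. Applying~\eqref{eq:nomove} to a successor and the set of earlier vertices gives $z(v)<\frac76$. So $v$ has a heavy edge to a later vertex, and the edge to its first successor is heavy. As $C$ is 2-connected, the subtree of that successor and the vertices before $v$ together form a connected set. This set receives weight more than $1+\frac7{12}$ from $v$. A second successor would therefore violate~\eqref{eq:nomove}.

Select either the usable vertices of even depth or those of odd depth, whichever have the larger sum of $s(v)$. For every selected $v$, replace the edge to its parent by the star $(v,B)$, where $B$ is the set of earlier vertices of $C$. Put all other tree edges into $Q$. Every non-root vertex is still attached to an earlier vertex, and every selected vertex has degree $1$ in $Q$. So this is a plan, and its credit is at least $U(C)/2$.

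\emph{Summing over the blocks.} From~\eqref{eq:count}, \eqref{eq:nu} and~\eqref{eq:s} we get
\[ N(C)\le2U(C)+3\slk(C)+3\sum_{v\textrm{ low or a cut vertex}}\sigma_C(v)+3\chi(C). \]
The low vertices that are not cut vertices contribute at most $3\omega(R)$ over all blocks. A ring $C\ne R$ contains a cut vertex $v$ with $\sigma_C(v)\ge\frac16$, so $3\chi(C)\le18\sigma_C(v)$. It remains to show that the sum of $\sigma_C(v)$, over all cut vertices $v$ and blocks $C\ni v$, is at most $2\slk(R)$. The coefficient of $\slk(R)$ is then $3+2(3+18)=45$.

A cut vertex $v$ has $\sigma_C(v)>0$ for at most one block $C$, and then $1-\deg_{C'}(v)\ge\sigma_C(v)$ for any other block $C'\ni v$. Also, for every block $C'$ and every $W\subseteq C'$,
\[ \sum_{v\in W}(1-\deg_{C'}(v))\le2\slk(C'). \]
For $W\ne C'$ this follows from $\slk(C'-W)\ge0$. For $W=C'$ the left-hand side equals $2\slk(C')+2-|C'|$. Summing over $C'$ completes the proof.
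\end{proof}

\begin{proof}[Proof (of Lemma~\ref{lem:local})]
Write $\slk=\slk(K_S)$. We maintain a partition of $K_S$ into connected \emph{pieces}, starting with a single piece. Whenever we put an edge into $Q$, we toggle the marks of its two ends. While some piece $R$ has a move at a vertex $v$, we do the following.
\begin{enumerate}
\item Let $B_0$ be the component of $R-v$ with $w(v,B_0)\ge\frac76$. Every other component $C$ of $R-v$ becomes a piece, and an edge of least price between $v$ and $C$ goes into $Q$. The vertex $v$ becomes a piece by itself.
\item If $v$ is now marked, create the star $(v,B_0)$ and make $B_0$ a piece.
\item Otherwise the move is of type (b). Put $vu$ into $Q$, create the star $(v,B)$, and make $B$ and $B_0-B$ pieces. The latter is connected, since it consists of $u$ and the other components of $B_0-u$.
\end{enumerate}
In both cases $v$ ends up odd. When all pieces are stuck, any plans for them complete our choices to a plan for $K_S$. Let $m$ be the number of moves made.

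In a move, the edges between the new pieces fall into \emph{groups}:
\begin{itemize}
\item one group for each component $C$, of weight $z_C\le\frac56$;
\item the star, of weight $z_1\ge\frac76$;
\item in step 3, the edges between $B_0-B$ and $B+v$, of weight $z_2$.
\end{itemize}
All these edges are incident to $v$ or $u$, so their total weight is at most $4$. A group of weight $z$ raises the number of pieces by $1$ and their total slack by $z-1$. Each move therefore raises the total slack by at most $2$, and raises the sum of $1+\slk(R)$ by at most $4$. If we leave out the $m$ pieces that are centres of stars, the final pieces satisfy
\begin{equation}\label{eq:pieces}
\sum_R\slk(R)\le\slk+2m,\qquad \sum_R(1+\slk(R))\le1+\slk+3m.
\end{equation}

\emph{The first plan} uses a spanning tree of minimum price in every piece. The pieces contribute at least $-\gamma\sum_R\slk(R)$ to its value. Each group contributes as follows: at least $-\gamma(1-z_C)$ for a component $C$, exactly $z_1-1$ for the star, and at least $-\gamma$ for the group of step 3. Now substitute $\sum_R\slk(R)=\slk+\sum_{\textrm{groups}}(z-1)$. The terms with $z_C$ cancel. Each move is left with at least $z_1-1-\gamma(z_1+z_2-1)$ if it uses step 3, and at least $(1-\gamma)(z_1-1)$ otherwise. Both are at least $\frac16-3\gamma=\frac1{15}$. Hence
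\[ \val_1\ge\tfrac1{15}m-\gamma\,\slk. \]

\emph{The second plan} applies Lemma~\ref{lem:stuck} to every piece. Let $U=\sum_RU(R)$, and let $N'$ be the number of groups plus $\sum_RN(R)$. One edge from each group, together with the trees of the pieces, forms a spanning tree of $K_S$. So $N_S\le N'$, and~\eqref{eq:value} gives
\[ \val_2\ge\tfrac12U-\gamma N'. \]

If $m=0$, then $N'\le2U+3\omega(K_S)+3\chi(K_S)+45\,\slk$. If $m\ge1$, we use $1+N(R)\le2U(R)+22+63\slk(R)$, which follows from Lemma~\ref{lem:stuck} and~\eqref{eq:omega}. By~\eqref{eq:pieces},
\[ N'\le m+2U+22(1+\slk+3m)+41(\slk+2m)\le2U+171m+63\,\slk. \]
In both cases
\[ \val_2\ge\tfrac{13}{60}N_S-\tfrac14\bigl(171m+63\,\slk+3\omega(K_S)+3\chi(K_S)\bigr). \]
We output the better plan. Its value is at least $\frac{649}{650}\val_1+\frac1{650}\val_2$, and in this combination the coefficient of $m$ is positive. Therefore
\[ 3000\,\val_S\ge N_S-\tfrac{45}{13}\bigl(\omega(K_S)+\chi(K_S)\bigr)-\left(100+\tfrac{945}{13}\right)\slk, \]
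which proves the claim.
\end{proof}

\section{New upper bound for $\Omega$}\label{sec:rest}

It remains to account for $\Omega$. In the clusters that contribute to it, we would like to create a gap at a child that is made odd by an edge leaving the cluster. A random spanning tree provides such an edge with constant probability.

\begin{lemma}\label{lem:rest}
We can sample a skeleton of expected cost at most $L-A'$, where $A'$ satisfies
\[ \Omega\le6000A'+146\,\cD. \]
\end{lemma}

\begin{proof}
If $D_S\ge\frac1{20}$, then~\eqref{eq:omega} gives $\omega(K_S)+\chi(K_S)\le7+6D_S\le146D_S$. Call $S$ \emph{relevant} if $D_S<\frac1{20}$ and $\omega(K_S)+\chi(K_S)>0$. It suffices to save $t_S(\omega(K_S)+\chi(K_S))/6000$ in expectation for each relevant $S$.

For a child $v$ of $S$, write $\deg(v)=\deg_{K_S}(v)$ and $\out(v)=x(\delta(v)\cap\delta(S))$. By Lemma~\ref{lem:weights}, we have $\out(v)\le2-\deg(v)$ whenever $\deg(v)\ge1$. The $x$-value of $E_S$ exceeds the total weight of $K_S$ by $\sum_u\exc(u)-\exc(S)+\slk(K_S)$. So for relevant $S$,
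\begin{equation}\label{eq:inside}
x(v,S\setminus v)+\exc(S)\le\deg(v)+\tfrac54D_S\le\deg(v)+\tfrac1{16}.
\end{equation}
For each relevant $S$ we fix a set $Y$ of children.
\begin{description}
\item[Type 1:] $\omega(K_S)>0$. Let $Y=\{r\}$, where $r$ has the largest degree among the children of degree less than $\frac74$. Put $\sigma=\deg(r)-1>0$. At most $4(2+2D_S)\le8.4$ children contribute to $\omega(K_S)$, each at most $\sigma$. If $K_S$ is a ring, then $\sigma\ge\frac16$. Hence $\omega(K_S)+\chi(K_S)\le14.4\sigma$.
\item[Type 2:] $\omega(K_S)=0$ and $K_S$ is a ring. Then all degrees are at least $\frac74$, so $\out(v)\le\frac14$ for all $v$. These numbers sum to at least $2$, so we can choose $Y$ with $\sum_{v\in Y}\out(v)\in[\frac14,\frac12]$.
\end{description}

Sample $T$ from Theorem~\ref{thm:trees}, and let $F$ consist of $T$ and the two edges at $o$. Independently, \emph{select} each relevant cluster with probability $\frac12$, and put each edge $e$ of $G[V]$ into a set $Z$ with probability $x_e/2$. Process the selected clusters from the top down. Suppose that $T[S]$ is connected, and that the current $F$ has exactly one edge from $Y$ to the outside of $S$. Let $r\in Y$ be the child at which this edge starts. We modify $F$ in the following two situations.
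\begin{enumerate}
\item $T$ has exactly one edge $g$ between $r$ and $S\setminus r$. We delete $g$ and create the gap $(r,S\setminus r,g)$. This lowers the cost by $c_g(1-\out(r))\ge t_S(1-\out(r))$.
\item $S$ has type 2, every child is connected in $T$, $T$ has exactly two edges $g,g'$ between $r$ and $S\setminus r$, and $Z$ contains a cheap edge of $E_S$ that joins the two components of $T[S\setminus r]$. We add this edge, delete $g$ and $g'$, and create the gap $(r,S\setminus r,g)$. This lowers the cost by at least $t_S(1-\out(r)-\gamma)$.
\end{enumerate}

Both savings are nonnegative. When $S$ is processed, the edges inside $S$ are still those of $T$. Filling the new gap with any edge between $r$ and $S\setminus r$ makes $S$ connected again. Later steps keep it connected and do not change $F\cap\delta(r)$, which has exactly one element. So the result is a skeleton.

Fix a relevant $S$. The graph $T[S]$ has $1+\exc(S)$ components on average, so it is connected with probability at least $0.95$. Condition on this event. The number of edges of the initial $F$ from $Y$ to the outside of $S$ is then a sum of independent Bernoulli variables. Its mean $\mu$ lies in $[\frac3{16},1]$. For type 2 this follows from the choice of $Y$. For type 1 it follows from $\out(r)\ge2-x(r,S\setminus r)$ and~\eqref{eq:inside}. Such a sum equals $1$ with probability at least
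\[ 1-e^{-\mu}-\tfrac12\mu^2\ge\tfrac18. \]

Suppose that it does equal $1$, and let $f$ be this edge. With probability at least $\frac18$, all of the following hold: $S$ is selected, $f$ does not belong to a selected cluster, and $Z$ has no edge from $Y$ to the outside of $S$. In that case $f$ is still the only such edge when $S$ is processed.

None of these events depends on the edges of $T$ or $Z$ inside $S$. The number of edges of $T$ between $r$ and $S\setminus r$ is at least $1$. By Theorem~\ref{thm:trees} and~\eqref{eq:inside}, its mean is at most $\deg(r)+\frac1{16}$.

For type 1 this mean is at most $\frac{29}{16}$, so the number equals $1$ with probability at least $\frac3{16}$. The expected saving is at least
\[ 0.95\cdot\tfrac1{64}\cdot\tfrac3{16}\cdot\sigma t_S\ge\frac{14.4\,\sigma t_S}{6000}. \]

For type 2, the number exceeds $2$ with probability at most $\frac{17}{32}$, and some child is disconnected with probability at most $\sum_v\exc(v)\le\frac1{80}$. So with probability at least $0.45$ neither happens. If $T[S\setminus r]$ then has two components, a heavy edge of the ring joins them. Hence $Z$ contains a suitable edge with probability at least $1-e^{-7/24}\ge\frac14$. The expected saving is at least
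\[ 0.95\cdot\tfrac1{64}\cdot0.45\cdot\tfrac14\cdot\left(\tfrac34-\gamma\right)t_S\ge\frac{t_S}{6000}. \qedhere\]
\end{proof}

\section{Applications to metric TSP and TSPP}\label{sec:applications}

We can now combine the bounds.

\begin{proof}[Proof (of Theorem~\ref{thm:main})]
We compute four tours and return the cheapest. One is the tour of Lemma~\ref{lem:small}. The other three are obtained by applying Lemma~\ref{lem:skeleton} to a minimum spanning tree and to the skeletons of Lemmas~\ref{lem:large} and~\ref{lem:rest}. Write the expected cost of the output as $\frac32L-\Gamma$. The last three tours show that
\[ \Gamma\ge\max(\Delta,A,A')\ge0. \]
Lemmas~\ref{lem:large} and~\ref{lem:rest} give
\[ \cN\le3000A+21000A'+684\,\cD\le24000\,\Gamma+684\,\cD, \]
and Lemma~\ref{lem:error} gives $\cD\le153\,\Gamma$. Substituting into Lemma~\ref{lem:small}, we get
\[ \tfrac32L-\Gamma\le1.47L+26880\,\Gamma+988\,\cD\le1.47L+178044\,\Gamma. \]
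Therefore $\Gamma\ge0.03L/178045>1.6\cdot10^{-7}L$.
\end{proof}

\begin{remark}
The proof never looks at two crossing near-minimum cuts. All parity correction uses the unmodified vector $x/2$, and the tour of Section~\ref{sec:small} needs no parity correction at all.
\end{remark}

\begin{theorem}\label{thm:path}
There is a randomized polynomial time algorithm for metric TSPP that, with high probability, returns a path of cost at most $\frac32-10^{-7}$ times the optimum.
\end{theorem}

\begin{proof}
Every tour costs at least $L$, and ours has expected cost at most $(\frac32-1.6\cdot10^{-7})L$. By Markov's inequality, its cost is at most $(\frac32-1.5\cdot10^{-7})L$ with probability bounded away from $0$. Repetition makes the failure probability exponentially small.

Traub, Vygen and Zenklusen~\cite{tvz} proved that, for all fixed $\alpha>1$ and $\varepsilon>0$, polynomially many calls to an $\alpha$-approximation algorithm for TSP give an $(\alpha+\varepsilon)$-approximation for TSPP in polynomial time. We apply this with $\varepsilon=5\cdot10^{-8}$.
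\end{proof}

\end{document}
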